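\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newcommand\cF{{\cal F}}
\newcommand\RR{{\mathbb R}}
\newcommand\ZZ{{\mathbb Z}}
\newcommand\ep{\varepsilon}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\vol}{vol}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\begin{document}
\title{Spectral gaps of transversally elliptic operators\\
and periodicity of the bicharacteristic flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
The purpose of this paper is to prove an inverse theorem for the wave group
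of an elliptic or transversally elliptic operator: a single large gap in the
spectrum forces the whole bicharacteristic flow to be almost periodic.
We begin with the classical situation.

Let $\Delta$ be the Laplacian of a closed connected Riemannian manifold $M$ of
dimension $n\ge2$. We call the eigenvalues of $\sqrt\Delta$ the frequencies of
$M$. If the geodesic flow has a period $T$, then the frequencies accumulate
near an arithmetic progression with difference $2\pi/T$, and the spectrum has
gaps of a fixed length at arbitrarily high frequency \cite{DG,We,CdV}.
In the opposite direction, Helton \cite{He} showed that the differences of the
frequencies are dense in $\RR$ as soon as one geodesic is not closed (see also
\cite{HPT}, and \cite{Ze} for metrics with very large multiplicities).
This statement gives no rate. The gaps near a frequency $\lambda$ are known to
be $O(1/\log\lambda)$ under various assumptions on the flow: absence of
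conjugate points \cite{Be}, bounds for the measure of the set of almost
closed geodesics \cite{Vo,CG}, or the presence of a hyperbolic closed geodesic
\cite{EN}.

We make no assumption on the flow, and we work in the setting of Kordyukov's
trace formula \cite{Ko} for transversally elliptic operators on a foliated
manifold. The main result (Theorem~\ref{t:main}) says that a gap of length
$g\ge C/\log\lambda$ at the frequency $\lambda$ produces a time
$t\le(2\pi+o(1))/g$ at which the transverse bicharacteristic flow is
$\lambda^{-1/15}$-close to the identity in the $C^1$ norm. The constant $2\pi$
is sharp. For the Laplacian this has the following consequences.
\begin{enumerate}
\item If $M$ has only $o(\lambda\log\lambda)$ distinct frequencies below
$\lambda$, then all its geodesics are closed.
\item Unless $M$ is finitely covered by a manifold with the cohomology ring
of a compact rank one symmetric space, \emph{every} smooth metric on $M$ has
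gaps $O(1/\log\lambda)$. The same bound holds on every surface with a
non-closed geodesic.
\item In both cases of 2, every real analytic metric satisfies Weyl's law
with remainder $O(\lambda^{n-1}/\log\log\log\lambda)$, in place of the
$o(\lambda^{n-1})$ of Duistermaat and Guillemin.
\end{enumerate}
We do not know whether 2 holds for all non-periodic Riemannian metrics on
spheres and projective spaces of dimension at least three. There we obtain the
bound only on a sequence of ranges $[\lambda_j,\lambda_j^2]$. We do not improve
the logarithm in any of the cases listed above where it was known, and we do
not claim that the rate in 3 is optimal.

The proof has an analytic and a dynamical part. The analytic part averages a
wave packet up to a logarithmic time, a device used in \cite{FND,EN}. It shows
that a gap forces every trajectory to return very close to its starting point,
at a time which depends on the trajectory. The main new step
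(Theorem~\ref{t:period}) produces one common time. It is a quantitative form of
Wadsley's theorem \cite{Wa}, and it uses the idea of Newman's theorem on
periodic maps \cite{Ne}. The topological conclusions then come from the contact
Bott--Samelson theorem \cite{FLS,Da}, and for the two-sphere from a winding
number argument related to those of \cite{GG,FLaS}.

\section{Preliminaries and main results}
Let $(M,\cF)$ be a closed connected foliated manifold of dimension $n$ and
codimension $q\ge2$, with conormal bundle $N^*\cF$. Following \cite{Ko}, we
consider an operator $A$ on half-densities with these properties:
\medskip\par
(A1) $A$ is a classical pseudodifferential operator of order two, and the
restriction of its principal symbol $a$ to $N^*\cF\setminus0$ is positive and
holonomy invariant;
\medskip\par
(A2) $A$ is nonnegative and essentially self-adjoint on smooth half-densities.
\medskip\par
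Put $P=\sqrt A$. The spectrum of $P$ in $L^2(M)$ need not be discrete.
By (A1), the Hamiltonian flow of $\sqrt a$ preserves the closed connected
manifold
$$
Y=\{\nu\in N^*\cF: a(\nu)=1\}.
$$
Its restriction $f_t$ to $Y$ is {\bf the transverse bicharacteristic flow}
\cite[Section 2]{Ko}. We denote its generator by $X$ and the restriction of the
Liouville form to $Y$ by $\alpha$. Since $\sqrt a$ is homogeneous of degree one,
\begin{equation}\label{e:alpha}
\alpha(X)=1,\qquad f_t^*\alpha=\alpha .
\end{equation}
The flow is {\bf periodic} if $f_t={\rm id}$ for some $t>0$.

\begin{ex}
If the leaves are points, $A$ is an elliptic operator and $f_t$ is a Reeb flow
on the cosphere bundle. For $A=\Delta$ it is the geodesic flow. If $A$ is the
transversal Laplacian of a bundle-like metric on a Riemannian foliation, then
$f_t$ is the flow of the geodesics orthogonal to the leaves.
\end{ex}

Embed $T^*M$ in a Euclidean space. For $y\in Y$ let $\iota_y$ be the inclusion
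of $T_yY$ in that space, and put
$$
\delta(t)=\max_{y\in Y}|f_ty-y|,\qquad
\delta_1(t,y)=|f_ty-y|+\|d_yf_t-\iota_y\|.
$$
Since $X$ has no zeros, we can fix $\tau,c_0>0$ such that
\begin{equation}\label{e:short}
|f_ty-y|\ge c_0|t|,\qquad |t|\le3\tau,\quad y\in Y.
\end{equation}
All constants below may depend on $A$.

\begin{thm}\label{t:main}
There is $C>0$ such that, for any $\kappa\in(0,1)$, the following holds for all
sufficiently large $\lambda$. If $r\ge C/\log\lambda$ and $P$ has no spectrum in
$(\lambda-r,\lambda+r)$, then there is a time $t$ with
$$
\tau\le t\le\frac{\pi+\kappa}{r},\qquad
\max_{y\in Y}\delta_1(t,y)\le\lambda^{-1/15}.
$$
\end{thm}

On the unit sphere there are gaps with $r\to1/2$, and the least period is
$2\pi$. Hence $\pi$ cannot be replaced by a smaller number.

\begin{thm}\label{t:ranges}
If the flow $f_t$ is not periodic, there are $C>0$ and $\lambda_j\to\infty$
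such that
\begin{equation}\label{e:gap}
\dist(\lambda,\spec P)\le\frac{C}{\log\lambda}
\end{equation}
for all $\lambda\in[\lambda_j,\lambda_j^2]$. In particular, if the set
$\spec P\cap[0,\lambda]$ has $o(\lambda\log\lambda)$ points as
$\lambda\to\infty$, then $f_t$ is periodic.
\end{thm}

Under (A1) and (A2) alone, \eqref{e:gap} can fail between these ranges.

\begin{ex}
On the round two-sphere, with longitude $\phi$, let
$P=(\Delta+1/4)^{1/2}-i\beta\partial_\phi$, where $\beta\in(0,1)$ is
irrational. The flow is the non-periodic flow of Katok \cite{Ka}. The
eigenvalues are $k+1/2+\beta m$ with $|m|\le k$. Suppose that
$|\beta-l/b|\le e^{-b^2}$ for infinitely many fractions $l/b$. Near
$\lambda=e^{b^2/2}$ the spectrum lies within $O(e^{-b^2/2})$ of
$1/2+b^{-1}\ZZ$. So it has gaps longer than $1/(2b)$, and \eqref{e:gap} fails.
\end{ex}

\begin{defn}
The flow $f_t$ is {\bf non-Liouville} if there is $C>0$ such that
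$\delta(t)\ge e^{-Ct}$ for all $t\ge\tau$.
\end{defn}

We say that a closed connected manifold has {\bf rank one type} if its
fundamental group is finite and the integral cohomology ring of its universal
cover is generated by one element.

\begin{thm}\label{t:top}
If $f_t$ is non-Liouville, then \eqref{e:gap} holds for all large $\lambda$.
The flow is non-Liouville in each of the following cases:
\begin{enumerate}
\item the leaves of $\cF$ are the fibers of a submersion $M\to B$, possibly the
identity map, and $B$ does not have rank one type;
\item $M$ is a Riemannian surface foliated by points, $A=\Delta$, and some
geodesic is not closed.
\end{enumerate}
\end{thm}

Case 1 covers every smooth metric on a manifold with infinite fundamental
group, on a product of two closed manifolds of positive dimension, or on a
$K3$ surface.

\begin{thm}\label{t:weyl}
Let $M$ be a closed connected real analytic Riemannian manifold of dimension
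$n\ge2$ whose geodesic flow is non-Liouville. Then the number $N(\lambda)$ of
its frequencies below $\lambda$, counted with multiplicity, satisfies
$$
N(\lambda)=(2\pi)^{-n}\omega_n\vol(M)\,\lambda^n+
O\Bigl(\frac{\lambda^{n-1}}{\log\log\log\lambda}\Bigr),
$$
where $\omega_n$ is the volume of the unit ball in $\RR^n$. In particular, this
holds for every real analytic metric on a manifold which does not have rank one
type.
\end{thm}

\section{Reduction to a statement about return times}
In this section we show that one trajectory which does not return gives an
upper bound for the gaps.

\begin{prop}\label{p:quasi}
There is $c>0$ such that, for any $\kappa>0$, the following holds for all
sufficiently large $\lambda$. Let $\tau\le T\le c\log\lambda$, and suppose that
some $y\in Y$ satisfies
\begin{equation}\label{e:noreturn}
|f_ty-y|\ge\lambda^{-1/5},\qquad \tau\le t\le T.
\end{equation}
Then $\dist(\lambda,\spec P)\le(\pi+\kappa)/T$.
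\end{prop}

\begin{proof}
By \cite[Section 3]{Ko}, there is a self-adjoint elliptic operator $P_2$ of
order one, with positive principal symbol $p$, such that $A-P_2^2$ has order
$-\infty$ in a conic neighborhood $V$ of $N^*\cF\setminus0$. The Hamiltonian
flow $\tilde f_t$ of $p$ extends $f_t$. Put
$$
h=1/\lambda,\qquad U(t)=e^{it(P_2-\lambda)}.
$$
By compactness of $Y$, all estimates below are uniform in $y$.

Write $y=(x_0,\xi_0)$. Near $x_0$ solve the equation $p(x,d\varphi)=1$ with
$\varphi(x_0)=0$ and $d\varphi(x_0)=\xi_0$. By Euler's identity, the vector field
$Z=\partial_\xi p(x,d\varphi)$ satisfies $Z\varphi=1$. So we can choose
coordinates centered at $x_0$ in which $x_1=\varphi$ and $Z=\partial_{x_1}$.
Fix a smooth function $\chi\ge0$ of $L^2$ norm one, supported in the unit ball,
and for small $s$ put
$$
u_s=h^{-n/8}\chi\bigl(h^{-1/4}(x+se_1)\bigr)e^{ix_1/h}|dx|^{1/2},\qquad u=u_0 .
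$$
The expansion of $P_2$ applied to an oscillating function gives
$$
\partial_su_s=i(P_2-\lambda)u_s+O_{L^2}(1).
$$
Indeed, the subprincipal term is $O(1)$, and the terms with two or more
derivatives of $\chi$ are $O(h^{1/2})$. Hence $U(s)u=u_s+O_{L^2}(|s|)$, and the
function $F(t)=\langle U(t)u,u\rangle$ satisfies, for small $t$,
\begin{equation}\label{e:F1}
F(t)=F_0(h^{-1/4}t)+O(|t|),\qquad F_0(s)=\int\chi(x+se_1)\chi(x)\,dx .
\end{equation}
The function $F_0$ has compact support, and $m=\int F_0>0$.

We have $u=\Op_h(b)u+O(h^\infty)$ for a symbol $b$ of the semiclassical class
$S_{1/4}$ supported within $O(h^{1/4})$ of $y$. We use Egorov's theorem up to
logarithmic times in the following form (see \cite{BR} and
\cite[Proposition 3.9]{DGu}). If $c$ is small, then, uniformly for
$|t|\le c\log\lambda$, the operator $U(-t)\Op_h(b)U(t)$ is the quantization of
a symbol of class $S_{1/3}$ supported in $\tilde f_t(\supp b)$, up to a
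smoothing operator of size $O(h^\infty)$. The theorem applies to $P_2$ because
$\supp b$ is away from the zero section.

For $c$ small, the set $\tilde f_t(\supp b)$ lies within $o(h^{1/5})$ of $f_ty$.
For $|t|\le\tau$ it lies within $O(h^{1/4})$ of $f_ty$. By \eqref{e:short} and
\eqref{e:noreturn}, it is therefore disjoint from $\supp b$ when
$C h^{1/4}\le t\le T$. Since $F(-t)=\overline{F(t)}$, we obtain
\begin{equation}\label{e:F2}
F(t)=O(h^\infty),\qquad Ch^{1/4}\le|t|\le T.
\end{equation}
These sets also stay in a fixed compact subset of $V$, so that
\begin{equation}\label{e:F3}
\|(A-P_2^2)U(t)u\|=O(h^\infty),\qquad |t|\le T.
\end{equation}

For a real function $\psi\in C_c^\infty(-1/2,1/2)$ put
$w_\psi=\int\psi(t/T)U(t)u\,dt$, and let $\Psi(s)=\int\psi(s+s')\psi(s')\,ds'$.
By \eqref{e:F1} and \eqref{e:F2},
$$
\|w_\psi\|^2=T\int\Psi(t/T)F(t)\,dt
=Th^{1/4}\bigl(m\|\psi\|^2_{L^2}+O(h^{1/4})\bigr).
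$$
Integration by parts gives $(P_2-\lambda)w_\psi=iT^{-1}w_{\psi'}$. Together with
\eqref{e:F3}, this yields
$$
(A-\lambda^2)w_\psi=2i\lambda T^{-1}w_{\psi'}-T^{-2}w_{\psi''}+O(h^\infty).
$$
It follows that
$$
\dist(\lambda^2,\spec A)\le\frac{2\lambda}{T}
\Bigl(\frac{\|\psi'\|_{L^2}}{\|\psi\|_{L^2}}+o(1)\Bigr).
$$
The infimum of $\|\psi'\|_{L^2}/\|\psi\|_{L^2}$ is $\pi$. We choose $\psi$
according to $\kappa$ and take square roots.
\end{proof}

\section{The common period}
This section uses only the compactness and connectedness of $Y$ and the
identities \eqref{e:alpha}.

\begin{thm}\label{t:period}
There is $C_0>0$ with the following property. Let $T\ge\tau$ and
$0<\ep\le e^{-C_0T}$. Suppose that for every $y\in Y$ there is $t\in[\tau,T]$
with $|f_ty-y|\le\ep$. Then there is $t_*\in[\tau,T+\ep^{1/20}]$ such that:
\begin{itemize}
\item[(a)] $\delta(t_*)\le\ep^{4/5}$, and $\delta_1(t_*,y)\le\ep^{1/3}$ for all
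$y\in Y$;
\item[(b)] $\delta_1(t_*/k,y)>\ep^{1/10}$ for all $y\in Y$ and all integers $k$
with $2\le k\le t_*/(2\tau)$.
\end{itemize}
\end{thm}

We write $u\prec v$ if $u\le e^{CT}v$ with a constant $C$ depending only on the
flow. Since $T\ge\tau$, this notation absorbs constants and powers of $T$. By
Gronwall's inequality, the derivatives of $f_t$ of any fixed order are
$\prec1$ for $|t|\le2T$. For a smooth function $H$ on a Euclidean ball of
radius $\rho$ we have
\begin{equation}\label{e:interp}
|dH|\le C\bigl(\rho^{-1}\sup|H|+\rho\sup|d^2H|\bigr).
\end{equation}
In particular,
\begin{equation}\label{e:interp2}
\max_y\delta_1(t,y)\prec\delta(t)^{1/2},\qquad |t|\le2T.
\end{equation}

We also use the Remez inequality of \cite{BG}. If $Q$ is a polynomial of degree
$d$, $U$ is a ball, and $E\subset U$ has relative measure $\mu$, then
\begin{equation}\label{e:remez}
\sup_U|Q|\le(C/\mu)^d\sup_E|Q|,
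\end{equation}
where $C$ depends only on the dimension. By Markov's inequality,
$\rho\sup_U|dQ|\le Cd^2\sup_U|Q|$, where $\rho$ is the radius of $U$.

Around each $y\in Y$ choose coordinates $(x_0,x')$, centered at $y$, in which
$X=\partial_{x_0}$. These flow boxes can be taken of a fixed size and with
uniform bounds.

\begin{lem}\label{l:branch}
There is $C_1>0$ with the following property. Let $\ep\le\rho\le e^{-C_1T}$, and
let $U$ be the coordinate ball of radius $\rho$ around $y$. There are at most
$CT$ times $t_i$, each at distance $\prec\rho$ from $[\tau,T]$, such that
$f_{t_i}U$ lies in the flow box and the maps
$$
F_i(z)=x'(f_{t_i}z)-x'(z),\qquad z\in U,
$$
have the following properties:
\begin{enumerate}
\item if $z\in U$ and $|f_tz-z|\le\ep$ for some $t\in[\tau,T]$, then
$|F_i(z)|\le C\ep$ for some $i$;
\item if $|F_i|+\rho|dF_i|\le\eta$ on $U$, then $|f_{t_i}z-z|\le C\eta$ on $U$.
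\end{enumerate}
\end{lem}

\begin{proof}
For $z$ and $t$ as in 1, we have $|f_ty-y|\prec\rho$. So $t$ is at distance
$\prec\rho$ from a time $t_i$ at which the trajectory of $y$ crosses
$\{x_0=0\}$, at distance $\prec\rho$ from $y$. Two such crossing times differ by
at least a fixed constant, which bounds their number. The diameter of
$f_{t_i}U$ is $\prec\rho$, so this set lies in the box if $C_1$ is large. The
coordinate $x'$ is constant along the flow in the box, and 1 follows.

For 2, put $s(z)=t_i+x_0(z)-x_0(f_{t_i}z)$, so that $s(y)=t_i$. The map
$g(z)=f_{s(z)}z$ is given by $g(z)=z+(0,F_i(z))$. By \eqref{e:alpha},
$$
g^*\alpha=\alpha+ds .
$$
Hence $|ds|\le C\eta/\rho$ and $|s-t_i|\le C\eta$ on $U$. Since
$f_{t_i}z=z+(t_i-s(z),F_i(z))$, the claim follows.
\end{proof}

The next lemma is Euclid's algorithm for approximate periods.

\begin{lem}\label{l:euclid}
Let $E\subset Y$ be nonempty and $D(t)=\sup_{z\in E}|f_tz-z|$. Suppose that
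$s_0,s_1\in[\tau,2T]$ and $D(s_0),D(s_1)\le\eta$. Then there are
$s\in[\tau,\min(s_0,s_1)]$ and positive integers $k_0,k_1$ such that
$$
D(s)\prec\eta,\qquad |s_0-k_0s|\prec\eta,\qquad |s_1-k_1s|\prec\eta.
$$
\end{lem}

\begin{proof}
We may assume $s_0\ge s_1$. Define $s_{i-1}=a_is_i+s_{i+1}$ with $a_i$ an
integer and $0\le s_{i+1}<s_i$. Stop at the first $l$ with $s_{l+1}<\tau$.
For $t=as+r$ with $a$ a positive integer, we have
$$
|f_rz-z|\le|f_tz-z|+\sum_{j=0}^{a-1}|f_{r+js}(f_sz)-f_{r+js}z|.
$$
Since $a_i\le s_{i-1}/\tau$, this gives
$$
\max\bigl(D(s_i),D(s_{i+1})\bigr)\le
e^{Cs_{i-1}}\max\bigl(D(s_{i-1}),D(s_i)\bigr).
$$
We have $s_{i+2}\le s_i/2$, so $\sum s_i\le8T$. Therefore $D(s_l)$ and
$D(s_{l+1})$ are $\prec\eta$. By \eqref{e:short}, also $s_{l+1}\prec\eta$.
Finally, each of $s_0,s_1$ has the form $ks_l+k's_{l+1}$ with integers
$0\le k'\le k\le2T/\tau$ and $k\ge1$. We take $s=s_l$.
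\end{proof}

The last lemma allows us to pass to a root of an approximate period without
losing accuracy.

\begin{lem}\label{l:newman}
There is $C_2>0$ with the following property. If $s\ge\tau$, $k$ is a positive
integer with $ks\le2T$, and $\delta_1(s,z)\le e^{-C_2T}$, then
$$
|f_sz-z|\le C|f_{ks}z-z|.
$$
\end{lem}

\begin{proof}
Put $g=f_s$ and $\eta=\delta_1(s,z)$, and work in the flow box around $z$.
For $0\le j\le k$ we have $|g^jz-z|\prec\eta$. The bound for the second
derivatives of $g$ then gives $\|dg(g^jz)-I\|\prec\eta$. As $k\le2T/\tau$, the
chain rule gives $\|dg^j(z)-I\|\prec\eta$. Next use the bound for the second
derivatives of $g^j=f_{js}$. If $C_2$ is large, it shows that
$\|dg^j-I\|\le1/2$ on the segment from $z$ to $gz$. Hence
$$
g^kz-z=\sum_{j=0}^{k-1}\bigl(g^j(gz)-g^j(z)\bigr)=\sum_{j=0}^{k-1}M_j(gz-z),
\qquad \|M_j-I\|\le\tfrac12 .
$$
The norm of the last sum is at least $k|gz-z|/2$.
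\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:period}]
Put $\rho=\ep^{1/10}$, and let $B(y,\rho)$ denote the ball in $Y$. We take
$C_0$ so large that each of the finitely many factors $e^{CT}$ below is less
than $\ep^{-1/100}$. By \eqref{e:short}, any time in $[\tau/2,2T]$ at which some
point is displaced by $\prec\rho^{1/2}$ is greater than $3\tau$.

We first find a period near each point. Apply Lemma~\ref{l:branch} to a
coordinate ball $U$ of radius $C\rho$ which contains $B(y,\rho)$. For some $i$,
the set where $|F_i|\le C\ep$ has relative measure at least $1/(CT)$ in $U$.
Let $Q$ be the Taylor polynomial of $F_i$ of degree $9$ at $y$. Then
$$
|F_i-Q|+\rho|d(F_i-Q)|\prec\rho^{10}=\ep\quad\text{on }U .
$$
By \eqref{e:remez} and Markov's inequality, $|F_i|+\rho|dF_i|\prec\ep$ on $U$.
Thus $t_y=t_i$ satisfies $3\tau<t_y\le T+\ep^{1/20}$ and
\begin{equation}\label{e:local}
|f_{t_y}z-z|\prec\ep,\qquad z\in B(y,\rho).
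\end{equation}

Next we make this period primitive. Let $k_y$ be the largest integer
$k\in[1,t_y/\tau]$ such that
$$
\delta_1(t_y/k,y)\le\rho^{1/2}.
$$
The value $k=1$ is admissible by \eqref{e:local} and \eqref{e:interp}.
Put $s_y=t_y/k_y$. For $z\in B(y,\rho)$ we have
$\delta_1(s_y,z)\le2\rho^{1/2}$. So Lemma~\ref{l:newman} and \eqref{e:local} give
\begin{equation}\label{e:prim}
|f_{s_y}z-z|\prec\ep,\qquad z\in B(y,\rho).
\end{equation}
By the maximality of $k_y$,
\begin{equation}\label{e:max}
\delta_1(s_y/k,y)>\rho^{1/2}\quad\text{for all integers $k$ with }
2\le k\le s_y/\tau .
\end{equation}

Now we compare neighboring points. Let $|y-y'|\le\rho/2$, and apply
Lemma~\ref{l:euclid} to $s_y$ and $s_{y'}$ on $E=B(y,\rho/2)$. We get $s>3\tau$
and positive integers $k,k'$ with
$$
|s_y-ks|\prec\ep,\qquad |s_{y'}-k's|\prec\ep,\qquad
\sup_{z\in E}|f_sz-z|\prec\ep .
$$
By \eqref{e:interp}, $\delta_1(s,y)\prec\rho$. It follows that
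$\delta_1(s_y/k,y)\prec\rho$ and $\delta_1(s_{y'}/k',y')\prec\rho$. By
\eqref{e:max}, $k=k'=1$. Therefore $|s_y-s_{y'}|\prec\ep$.

Any two points of $Y$ are joined by a chain of $O(1/\rho)$ such steps. The
accuracy in \eqref{e:prim} is the same at every point, so the errors only add
up. Fix a point $y_0$ and put $t_*=s_{y_0}$. Then
$$
|t_*-s_y|\prec\ep/\rho=\ep^{9/10},\qquad y\in Y.
$$
Together with \eqref{e:prim}, this gives $\delta(t_*)\prec\ep^{9/10}$, and (a)
follows from \eqref{e:interp2}. Together with \eqref{e:max}, it gives
$\delta_1(t_*/k,y)>\frac12\ep^{1/20}$ for $2\le k\le t_*/(2\tau)$, which implies
(b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Put $T=(\pi+\kappa/2)/r$ and $\ep=\lambda^{-1/5}$. For $C$ large we have
$T\le c\log\lambda$ and $\ep\le e^{-C_0T}$. We use Proposition~\ref{p:quasi}
with $\kappa/4$ in place of $\kappa$. For the time $\tau$ its hypothesis holds by
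\eqref{e:short}, so $r\le(\pi+\kappa/4)/\tau$ and $T>\tau$. For the time $T$ its
conclusion is false, so no point satisfies \eqref{e:noreturn}.
Theorem~\ref{t:period} now gives a time $t_*\le T+\ep^{1/20}$ with
$\delta_1(t_*,y)\le\lambda^{-1/15}$ for all $y$. Since $r$ is bounded,
$t_*\le(\pi+\kappa)/r$ for large $\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:ranges}]
Fix a small $c'>0$, and put $T_j=c'2^j$, $\ep_j=e^{-2^j/5}$ and
$C=2(\pi+1)/c'$. Suppose that, for every large $j$, the estimate \eqref{e:gap}
fails at some $\lambda\in[e^{2^j},e^{2^{j+1}}]$. We show that the flow is
periodic.

For such a $\lambda$ we have $\dist(\lambda,\spec P)>(\pi+1)/T_j$. By
Proposition~\ref{p:quasi}, the hypothesis of Theorem~\ref{t:period} holds for
$(T_j,\ep_j)$. Let $t_j$ be the resulting time. Apply Lemma~\ref{l:euclid} to
$t_j$ and $t_{j+1}$ with $E=Y$ and $T=T_{j+1}$. We get $s\in(3\tau,t_j]$ and a
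positive integer $k$ with
$$
\delta(s)\prec\ep_j^{4/5},\qquad |t_{j+1}-ks|\prec\ep_j^{4/5}.
$$
By \eqref{e:interp2}, $\delta_1(t_{j+1}/k,y)\prec\ep_j^{2/5}$. For $c'$ small this
is less than $\ep_j^{1/5}=\ep_{j+1}^{1/10}$. So $k=1$ by (b), and
$t_{j+1}\le t_j+\ep_j^{1/2}$. The sequence $t_j$ is therefore bounded. By (a),
any of its limit points is a period of the flow.

For the last statement, note that \eqref{e:gap} on $[\lambda_j,2\lambda_j]$
gives at least a constant multiple of $\lambda_j\log\lambda_j$ distinct points
of the spectrum.
\end{proof}

\section{Topological obstructions}
In this section we prove Theorem~\ref{t:top}. Suppose first that
$\delta(t)\ge e^{-C't}$ for all $t\ge\tau$. A gap with $r\ge C/\log\lambda$ would
give, by Theorem~\ref{t:main}, a time $t\le4C^{-1}\log\lambda$ with
$\delta(t)\le\lambda^{-1/15}$. For $C>60C'$ this is impossible, which proves
\eqref{e:gap}. It remains to treat the two cases.

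\begin{proof}[Proof in case 1]
By holonomy invariance, $\sqrt a$ descends from $N^*\cF$ to a positive
homogeneous function on $T^*B\setminus0$. The flow $f_t$ covers the Reeb flow of
this function on the cosphere bundle of $B$. The projection is Lipschitz and
onto, so it suffices to treat the case $M=B$.

We use the following theorem (\cite{FLS} for Reeb flows, \cite{Da} in general).
Let $B$ be a closed connected manifold of dimension at least two. If there is a
positive Legendrian isotopy in its cosphere bundle which starts and ends at the
same fiber, then $B$ has rank one type. Here an isotopy is positive if $\alpha$
is positive on its velocity.

Let $L\subset Y$ be a fiber. A neighborhood of $L$ can be identified, together
with its contact form, with a neighborhood of the zero section of the jet space
$J^1L$ \cite{Ge}. The flow then adds a constant to the value of a jet. Fix
$\sigma\in(0,\tau)$ so that this neighborhood contains the jets of all functions
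$\varphi$ with $|\varphi|,|d\varphi|\le2\sigma$. There is $\eta>0$ such that the
inequality $\max_y\delta_1(t,y)\le\eta$ implies that $f_tL$ is the graph of
$j^1\varphi$ for a function with $|\varphi|,|d\varphi|<\sigma/2$.

Suppose that this inequality holds for some $t\ge\tau$. Choose a smooth function
$\beta$ on $[t-\sigma,t]$ which equals $0$ near $t-\sigma$, equals $1$ near $t$,
and satisfies $0\le\beta'\le2/\sigma$. Put
$$
L_s=f_sL\quad(0\le s\le t-\sigma),\qquad
L_s=j^1\bigl((1-\beta(s))\varphi+s-t\bigr)\quad(t-\sigma\le s\le t).
$$
This is a smooth Legendrian isotopy with $L_0=L_t=L$. It is positive because
$1-\beta'\varphi>0$. This contradicts the assumption on $B$.

Thus $\max_y\delta_1(t,y)>\eta$ for all $t\ge\tau$. By \eqref{e:interp2}, the
flow is non-Liouville.
\end{proof}

\begin{proof}[Proof in case 2]
We assume that the geodesic flow is not non-Liouville and prove that it is
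periodic. By case 1, $M$ is $S^2$ or $\RR P^2$. In the second case, a map $f_t$
close to the identity lifts to a map of the unit tangent bundle of $S^2$ which
is close to the identity or to the deck involution. The displacement of the lift
of $f_{2t}$ is then at most $e^{Ct}\delta(t)$. So we may assume $M=S^2$.

There are $T_j\ge\tau$ with $\delta(T_j)\le\ep_j=e^{-jT_j}$. For large $j$,
Theorem~\ref{t:period} gives times $t_j$ with the properties (a) and (b). If they
have a bounded subsequence, the flow is periodic. Suppose that $t_j\to\infty$.

Identify $Y$ with the unit tangent bundle, and let $R(v)=-v$. By the theorem of
Lyusternik and Schnirelmann there is a simple closed geodesic $\gamma$. Let $l$
be its length, $\Gamma_\pm\subset Y$ the two closed trajectories over it, and
$\Pi\in SL(2,\RR)$ the linear Poincar\'e map of $\Gamma_+$. By (a), there are
integers $k_j\to\infty$ with
\begin{equation}\label{e:kj}
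|t_j-k_jl|\le C\ep_j^{4/5},\qquad \Pi^{k_j}\to I.
\end{equation}
We claim that $\Pi=I$.

Choose a diffeomorphism of $M$ onto the round sphere which, near $\gamma$, sends
the point with Fermi coordinates $(s,y)$ to the point with longitude
$2\pi s/l$ and latitude $y$. Under this map a direction $v\in Y$ determines an
oriented great circle. Let $\vartheta(v)\in\RR/2\pi\ZZ$ be the longitude of the
pole of that circle. It is defined for $v\notin\Gamma_+\cup\Gamma_-$, and
$\vartheta\circ R=\vartheta+\pi$.

Let $\hat Y$ be obtained from $Y$ by replacing each $\Gamma_\pm$ with its bundle
of normal directions. This is a compact connected manifold with boundary. The
function $\vartheta$, the involution $R$ and the flow extend continuously to
$\hat Y$. A point of the boundary torus over $\Gamma_+$ is given by a point
$\gamma(s)$ and the data $(J,J')$ of a normal Jacobi field, up to a positive
factor. On this torus
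\begin{equation}\label{e:theta}
\vartheta=\frac{2\pi s}{l}-\arg\Bigl(J-\frac{il}{2\pi}J'\Bigr)+{\rm const}.
\end{equation}

Let $w_j(v)\in\RR$ be the total change of $\vartheta$ along the trajectory of
$v\in\hat Y$ during the time $[0,t_j]$. The maps $f_{t_j}$ preserve $\Gamma_\pm$
and converge to the identity in $C^1$. So their extensions to $\hat Y$ converge
to the identity uniformly. Since $\hat Y$ is connected,
$w_j=2\pi m_j+o(1)$ uniformly, with $m_j\in\ZZ$. The relation $Rf_t=f_{-t}R$
gives $w_j(Rf_{t_j}v)=-w_j(v)$. Hence $m_j=0$ for large $j$.

Let $G:\RR\to\RR$ describe the change of the argument in \eqref{e:theta} during
one turn around $\gamma$, and put $G_0=G-2\pi$. This is a lift of the action of
$\Pi$ on the circle of rays. By \eqref{e:kj} and \eqref{e:theta}, the fact that
$w_j\to0$ means that $G_0^{k_j}$ converges uniformly to the identity. So $G_0$
has translation number zero, and therefore a fixed point. Thus $\Pi$ has
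positive eigenvalues. Since $\Pi^{k_j}\to I$, it follows that $\Pi=I$, as claimed.

The differential of the flow preserves $X$ and $\ker\alpha$. Hence
$\delta_1(l,v)=0$ for $v\in\Gamma_+$. By \eqref{e:kj},
$\delta_1(t_j/k_j,v)\le C\ep_j^{4/5}$. As $k_j\ge2$ and $l>3\tau$, this contradicts
(b) for large $j$.
\end{proof}

\section{The real analytic case}
In this section $f_t$ is the geodesic flow of a real analytic metric. We take the
embedding of $Y$ and the flow boxes to be analytic, and we denote by $\mu$ the
normalized Liouville measure on $Y$. Put
$$
E(T,\ep)=\{y\in Y:\ |f_ty-y|\le\ep\ \text{ for some }t\in[\tau,T]\}.
$$

\begin{lem}\label{l:measure}
If $f_t$ is non-Liouville, there is $C_3>0$ such that
$\mu(E(T,\ep))<1/T$ whenever $T$ is large and $\log(1/\ep)\ge\exp(e^{C_3T})$.
\end{lem}

\begin{proof}
By Gronwall's inequality there is a radius $\rho_0=e^{-CT}$ with the following
property. The maps $f_t-{\rm id}$ for $|t|\le2T$, and the maps $F_i$ of
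Lemma~\ref{l:branch}, extend holomorphically to complex coordinate balls of
radius $\rho_0$, and are bounded there by a constant. Put
$\rho=e^{-C_4T}\rho_0$, with $C_4$ large.

Suppose that $\mu(E(T,\ep))\ge1/T$. Then $E(T,\ep)$ has relative measure at
least $1/(CT)$ in some coordinate ball $U$ of radius $\rho$. By
Lemma~\ref{l:branch}, for some $i$ the set where $|F_i|\le C\ep$ has relative
measure at least $1/(CT^2)$ in $U$.

Let $Q$ be the Taylor polynomial of $F_i$ of degree
$d=\lceil2\log(1/\ep)/(C_4T)\rceil$. By Cauchy's estimates, for $T$ large,
$$
|F_i-Q|+\rho|d(F_i-Q)|\le e^{-C_4Td/2}\le\ep\quad\text{on }U.
$$
The loss in \eqref{e:remez} and in Markov's inequality is at most
$Cd^2(CT^2)^d$, which is less than $\ep^{-1/2}$ for $T$ large. By
Lemma~\ref{l:branch}, the time $t=t_i\in[\tau/2,2T]$ satisfies
$$
|f_tz-z|\le C\ep^{1/2},\qquad z\in U.
$$

We now spread this estimate over $Y$. There are constants $K>2$ and
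$\beta\in(0,1)$ with the following property. If a holomorphic function is bounded
by $1$ on a complex ball of radius $K\rho$, and by $\eta$ on the concentric real
ball of radius $\rho$, then it is bounded by $C\eta^\beta$ on the real ball of
radius $2\rho$. This follows again from \eqref{e:remez}, applied to a Taylor
polynomial of degree proportional to $\log(1/\eta)$. The same holds, with other
constants, if $2$ is replaced by any fixed factor.

Every point of $Y$ is reached from $U$ by a chain of $N\le C/\rho$ such steps.
Hence
$$
\delta(t)\le C\ep^{\beta^N/2}.
$$
Here $\beta^N\ge\exp(-e^{CT})$. If $C_3$ is large, the right-hand side is smaller
than $e^{-T^2}$ for large $T$. This contradicts \eqref{e:short} if $t\le\tau$,
and the non-Liouville property if $t\ge\tau$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:weyl}]
We use the following case of a theorem of Canzani and Galkowski
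\cite[Theorem 2]{CG}. Let $T(R)$, $0<R<1$, be a positive decreasing function with
$T(R)=o(\log(1/R))$ as $R\to0$ and
$$
0\le-\frac{d}{dR}\log T(R)\le\frac1{R\log(1/R)} .
$$
Let $P_R$ be the set of $y\in Y$ such that $f_tB(y,R)$ meets $B(y,R)$ for some $t$
with $\tau\le|t|\le T(R)$. If the $R$-neighborhood of $P_R$ has measure
$O(1/T(R))$ as $R\to0$, then the remainder in Weyl's law is
$O(\lambda^{n-1}/T(1/\lambda))$.

Take $T(R)=c\log\log\log(R^{-1}+K)$, with $K$ large and $c$ small. This function
satisfies the conditions above. Every point $z$ of the $R$-neighborhood of $P_R$
satisfies $|f_tz-z|\le e^{CT(R)}R$ for some $t\in[\tau,T(R)]$. So, for small $R$,
this neighborhood lies in $E(T(R),R^{1/2})$. If $c<1/(2C_3)$, then
Lemma~\ref{l:measure} bounds its measure by $1/T(R)$. This proves the estimate of
the remainder. The last statement follows from Theorem~\ref{t:top}.
\end{proof}

\end{document}
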